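# The Bank–Hayman conjecture in order two, and a second-order Malmquist theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every meromorphic solution of a second-order algebraic differential equation satisfies $T(r,f)<a\exp(br^c)$. This was conjectured by Bank in 1975 and is the order-two case of Hayman's "classical conjecture". We also determine, up to birational equivalence, the forms that a second-order equation can take if it has one meromorphic solution satisfying no first-order equation.

## 1. Introduction

Let $f$ be meromorphic in $\mathbb C$ and satisfy $\Phi(z,f,f',\dots,f^{(n)})=0$, where $\Phi\ne0$ is a polynomial. Hayman [H] conjectured that
$$T(r,f)<a\exp_{n-1}(br^c)$$
for some constants $a,b,c$. The case $n=2$ was posed earlier by Bank [Ba]; see [CNW] for the history.

**Known results on growth.** The case $n=1$ is Gol'dberg's theorem [Go]. For $n=2$ the conjecture has, to my knowledge, been proved only for special classes:

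- equations homogeneous in $f,f',f''$ (Steinmetz [St]);
- entire solutions, under a condition on the dominant terms (Hayman [H]);
- various Painlevé transcendents (see [GLS]);
- Hayman's equation (Chiang–Halburd [CH], Halburd–Wang [HW], Zhang [Z]);
- several autonomous families (Conte–Ng–Wu [CNW], Ng–Wu [NW]).

Bank's general estimates [Ba] involve counting functions of $f$ itself.

**Known results on structure.** By Malmquist's theorem, a first-order equation with one transcendental meromorphic solution reduces to a Riccati or a Weierstrass equation (see [E]). In dimension two, Bustinduy and Giraldo [BG] proved that a polynomial vector field with one complete non-algebraic trajectory is complete. Guillot [Gu] proved that a meromorphic vector field on a compact Kähler surface with one Zariski-dense single-valued maximal solution is, bimeromorphically, either holomorphic or fibration-preserving; see [ZMY] for a recent application. Both theorems concern autonomous systems. A general second-order equation is a vector field in dimension three.

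**New results.**

**Theorem A.** *If $f$ is meromorphic in $\mathbb C$ and $\Phi(z,f,f',f'')=0$ for a nonzero polynomial $\Phi$, then $T(r,f)<a\exp(br^c)$ for some $a,b,c>0$.*

The functions $\exp(\exp z^j)$ show that the form of the bound is optimal. The proof also applies when $f$ is meromorphic only for large $|z|$ and the coefficients are meromorphic at infinity. We make no claim for $n\ge3$.

Let $F\subset F_1$ be differential fields, with $F_1/F$ of transcendence degree one. The extension is a *Riccati step* if $F_1=F(w)$ with $w'=a_0+a_1w+a_2w^2$ and $a_i\in F$. It is a *Weierstrass step* if $\bar FF_1=\bar F(u,v)$, where $v^2=4u^3-g_2u-g_3$ is a smooth cubic over $\mathbb C$ and $u'/v\in\bar F$. Let $\mathcal A$ be the algebraic closure of $\mathbb C(z)$.

**Theorem B.** *Let $f$ be as in Theorem A, and suppose that it satisfies no first-order algebraic differential equation. Put $L=\mathcal A(f,f',f'')$. Then at least one of the following holds.*

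1. *$L$ is the function field of a smooth projective surface over $\mathcal A$ on which $d/dz$ has no poles.*
2. *$L$ is obtained from $\mathcal A$ by two steps, each Riccati or Weierstrass.*
3. *$L=\mathcal A(q,p)$, where $(q,p)$, as a function of some nonconstant $t\in\mathcal A$, solves the Hamiltonian system of one of the six Painlevé equations with constant parameters. The degenerate forms of the third equation are included.*
4. *$L=\mathcal A(x,y,p)$, where $y^2=x(x-1)(x-t)$ and*
$$x'=\kappa\big(yp+x(x-1)\big)+2\alpha y,\qquad p'=-\tfrac\kappa2\big((x-t)p+y\big)-\alpha x+\beta .$$
*Here $t\in\mathcal A\setminus\{0,1\}$, $\alpha,\beta\in\mathcal A$, and $\kappa=t'/(t(t-1))$.*

The fields in case 1 are the classical ones "without movable singularities" of [Bu]. Case 4 is the inhomogeneous form of Picard's case of Painlevé VI. The equation may have any degree in $f''$, and nothing is assumed about its other solutions.

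**Method.** The key idea of [BG] is that one Zariski-dense complete trajectory controls, through McQuillan's theory, the poles of the whole vector field. We apply this idea to a surface over a field of functions of $z$, with a derivation that is not linear over that field. McQuillan's classification is not available there. Instead we adapt the mechanism behind it, his refined tautological inequality [M], to show that the solution defines a nef class orthogonal to all polar curves (§3). The Hodge index theorem then restricts the surface (§§4–5), and the growth is estimated in each resulting case (§6).

## 2. Preliminaries

Throughout, $|z|$ and $r$ are large, and $c$ is a constant that may change from line to line. We write $g^\#=|g'|/(1+|g|^2)$.

### Fields and models

Let $\mathcal M$ be the union, over $q\geq1$, of the fields of germs of functions of $\zeta=z^{1/q}$ meromorphic in some region $R<|\zeta|<\infty$. Let $\mathcal P\subset\mathcal M$ be the algebraically closed field of convergent Puiseux series at infinity. We embed $\mathcal A$ in $\mathcal P$. Each estimate below takes place on a fixed finite cover of $\{|z|>R\}$, which affects only constants.

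Every $g\in\mathcal M$ is the product of an element of $\mathcal P$ and a function meromorphic in the whole $\zeta$-plane. Thus Nevanlinna theory [La] holds in $\mathcal M$ up to $O(\log r)$. In particular, $T(r,g)/\log r\to\infty$ if $g\notin\mathcal P$, and
$$m(r,g'/g)=O(\log^+T(r,g)+\log r)\tag{1}$$
outside a set of finite measure.

Let $k$ be $\mathcal A$ or $\mathcal P$, and put $\delta=d/dz$. Let $L\subset\mathcal M$ be a finitely generated extension of $k$ that is stable under $\delta$. Its constants are $\mathbb C$. A *model* is a smooth projective variety $S/k$ with function field $L$. A prime divisor is *polar* if $\delta$ does not preserve its local ring. This depends only on the valuation. In local coordinates on a surface,
$$\delta=\partial+\delta(x)\partial_x+\delta(y)\partial_y,\tag{2}$$
where $\partial$ is the regular derivation that extends $\delta|_k$ and kills $x,y$. So there are finitely many polar curves, and $\delta$ is regular off their union, the *polar locus*.

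### Characteristic functions

Any open cover of $S$ can be refined to a finite cover by affine sets $V_\alpha=\{s_\alpha\neq0\}$, where the $s_\alpha$ are sections of one ample bundle $A$. The ratios $s_\alpha/s_\beta\in L$ are functions of $z$. Call $\beta$ *dominant at $z$* if $|(s_\alpha/s_\beta)(z)|\le1$ for all $\alpha$. The ring $\mathcal O(V_\beta)$ is integral over $k[s_\alpha/s_\beta]_\alpha$, and elements of $k$ have polynomial growth. Hence
$$\text{each }g\in\mathcal O(V_\beta)\text{ is holomorphic, with }|g(z)|\le|z|^c,\text{ wherever }\beta\text{ is dominant.}\tag{3}$$

Let $Z\subsetneq S$ be a closed subscheme whose ideal on $V_\beta$ is generated by the $e_{\beta j}$. With $\beta$ dominant at $z$, put
$$\lambda_Z(z)=-\log\max_j|e_{\beta j}(z)|,\qquad n_Z(z)=\min_j\operatorname{ord}_z e_{\beta j}.$$
Let $T(r,Z)$ be the mean of $\lambda_Z$ on $|z|=r$ plus the counting function of $n_Z$, normalized by the number of sheets.

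We use the standard formalism of Weil functions (see [Si]). Its proofs involve only finitely many elements of $k$ at a time, so the usual bounded errors become logarithmic.

- Up to $O(\log|z|)$, and up to finitely many $z$, respectively, $\lambda_Z$ and $n_Z$ are independent of choices, nonnegative, additive for products of ideals, and compatible with birational pull-back.
- For divisors, $T(r,Z)$ depends only on the linear equivalence class, up to $O(\log r)$.
- For $g\in L$ we have $T(r,g)=O(T(r,A)+\log r)$. So $T(r,A)/\log r\to\infty$ if $L\not\subset\mathcal P$.

The Ahlfors–Shimizu formula gives, for increasing $M\ge1$,
$$|(s_\alpha/s_\beta)'|\le M(|z|)\text{ wherever }\beta\text{ is dominant}\ \Longrightarrow\ T(r,A)=O(r^2M(r)^2).\tag{4}$$

### First-order fields

**Lemma 1** (Fuchs, Poincaré; see [Ma], [MP]). *Let $F_1/F$ be a differential function field of one variable with constants $\mathbb C\subset F$, and let $F$ be algebraically closed in $F_1$. Suppose that the derivation is regular on the associated smooth projective curve. Then the genus is at most one. In genus one the extension is a Weierstrass step. In genus zero, given a rational point, it is a Riccati step.*

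In higher genus $\bar FF_1$ would be generated over $\bar F$ by constants, which is excluded here. The rational point will always exist, by Tsen's theorem.

**Lemma 2.** *Let $L_1\not\subset\mathcal P$ be a field as above, of transcendence degree one over $k$. Then $\delta$ is regular on its model. Moreover, every $Q\in L_1$ has the following properties.*

(a) *$Q$ has finite order.*

(b) *The large poles $z_j$ of $Q$ have bounded orders $\nu_j$, and $|z_j|^{-c}\le|(z-z_j)^{\nu_j}Q(z)|\le|z_j|^c$ for $|z-z_j|\le|z_j|^{-c}$.*

(c) *If $\nu\geq0$ bounds the $\nu_j$, and $d(z)=\min(1,\inf_j|z-z_j|)$, then $|Q(z)|\le\exp(|z|^c)\,d(z)^{-\nu}$.*

*Proof.* At a polar point $p$ with coordinate $x$, the function $x^{m-1}\delta x$ is a unit for some $m\ge2$. By (3), $n_p(z)=0$ and $\lambda_p\le\log^+|x'/x|+O(\log|z|)$. Since $p$ is ample, this contradicts (1). So $\delta$ is regular.

We may assume $Q\notin k$. Applying (3) to the cover $\{Q\ne\infty\}$, $\{Q\neq0\}$ gives $Q^\#\le|z|^c$, and hence (a).

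Use a fine cover. A chart dominant at $z_j$ contains a pole $p$ of $Q$. In this chart $1/Q=x^{n}\cdot\text{unit}$, and $x(z_j)=0$. If $(\delta x)(p)=0$, then $x'/x$ would be holomorphic at $z_j$, which is absurd. So $x'(z_j)$ is the value of the nonzero element $(\delta x)(p)\in k$. Thus $\nu_j=n$, and the leading coefficient of $1/Q$ at $z_j$ has modulus between $|z_j|^{-c}$ and $|z_j|^c$. The bound on $Q^\#$ gives $|1/Q|\le1$ on a disc of radius $|z_j|^{-c}$ about $z_j$. Cauchy's estimates give (b).

By (b), at most one pole lies within $|z|^{-c}$ of $z$. The Poisson–Jensen formula and (a) now give (c). ∎

## 3. One solution controls all polar curves

In §§3–5, $L\not\subset\mathcal P$ has transcendence degree two over $k$.

**Proposition 3.** *Some model carries a nonzero nef real class $\tau$ such that $\tau\cdot C=0$ for every polar curve $C$.*

### 3.1. The class

Fix an ample $A$ on one model. Fix also an ultrafilter on $(1,\infty)$ containing the complements of all sets of finite measure. On any model $S$, set
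$$\tau_S\cdot Z=\lim T(r,Z)/T(r,A)$$
along this ultrafilter. The limit is finite, linear in $Z$, nonnegative on effective divisors, and not identically zero. It vanishes when $Z$ is numerically trivial, because adding any multiple of such a $Z$ preserves ampleness. So $\tau_S$ is a nonzero nef class.

Let $\pi:S'\to S$ be the blow-up of a point $p$, with exceptional curve $E$. Put $e(p)=\lim T(r,p)/T(r,A)$. Then $\tau_{S'}=\pi^*\tau_S-e(p)E$, so
$$0\le\tau_{S'}^2=\tau_S^2-e(p)^2.\tag{5}$$

### 3.2. Reduction of singularities

Let $B$ be a simple normal crossing (snc) curve containing the polar locus. For a component $C$, let $m(C)\geq0$ be the largest pole order along $C$ of $\delta g/g$, for $g\in L^*$. At a smooth point $p$ of $B=\{x=0\}$, write
$$\delta x/x=a/x^m,\qquad\delta y=b/x^m.\tag{6}$$
At a node of $B=\{xy=0\}$, write
$$\delta x/x=a/(x^my^n),\qquad\delta y/y=b/(x^my^n).\tag{7}$$
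Here $m,n$ are the orders of the branches, and $a,b$ are regular. If $m\ge1$, then by (2) $a$ and $b$ do not both vanish identically on $C=\{x=0\}$.

When $m\geq1$, call $C$ *transverse* if $b|_C\equiv0$, and *tangent* otherwise. Tangent components are polar. A transverse component is polar exactly when $m\ge2$. At a smooth point with $m\ge1$, put
$$h(p)=\min\big(1+\operatorname{ord}_p a|_C,\ \operatorname{ord}_p b|_C\big).$$
A change of coordinates multiplies $a|_C$ and $b|_C$ by units and adds a multiple of $b|_C$ to $a|_C$. So these notions are intrinsic.

Call $(S,B)$ *good* if every $m(C)\ge1$, if $h\le1$ at all smooth points, and if $(a,b)\neq(0,0)$ at all nodes.

**Lemma 4.** *A good pair exists.*

*Proof.* We use the Newton polygon method. For now allow components with $m=0$. Call a smooth point bad if $m\ge1$ and $h\ge2$. Call a node bad if $(x^my^n,a,b)$ is not the unit ideal. There are finitely many bad points.

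At a bad point $p$, consider the fractional ideal $\mathfrak a=(1,\delta x/x,\delta y/y)$. Blow up $p$ and then, repeatedly, nodes of the total transform of $\{xy=0\}$ above $p$. Replace $B$ by its total transform. The coordinate changes are monomial, so $\mathfrak a$ pulls back to the analogous ideal in each chart. Continue until the divisors corresponding to the edges of the Newton polygon of $\mathfrak a$ have appeared. Then $\mathfrak a$ is generated by a monomial at each of these nodes, so none of them is bad. This includes the point on the strict transform of $\{y=0\}$ when that curve is not in $B$: there the ideal $(x^my,ya,b)$ is $(1)$ or $(y)$.

This removes all bad nodes. Now let $p$ be a bad smooth point, with invariants $(h,m)$. We show that every new bad point has lexicographically smaller invariants $(h',m')$.

Such a point lies on an exceptional curve with coprime weights $(\operatorname{ord}x,\operatorname{ord}y)=(q,s)$, at a finite nonzero value of $w=y^q/x^s$. Let $d$ be the least weight occurring in $x^my$, $ya$, $b$. Then $m'=qm+s-d$. As $m'\ge1$, the term $x^my$ has weight greater than $d$. Since $y^h$ occurs in $ya$ or $b$, we have $d\le sh$.

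Write the weight-$d$ parts of $ya$ and $b$ as $x^iy^j\alpha(w)$ and $x^iy^j\beta(w)$, where $j$ is the least exponent of $y$ occurring in them. The polynomials $\alpha,\beta$ have degree at most $(h-j)/q$. Up to units, the new $b$ restricts to $q\beta-s\alpha$, and the new $a$ restricts to an independent linear combination of $\alpha$ and $\beta$.

If $q\beta\ne s\alpha$, then $h'\le h/q$. If $q\beta=s\alpha$, then $j\ge1$, because $y$ divides $ya$. In that case $h'\le1+(h-1)/q$. In both cases $h'\le h$. Equality forces $q=1$ and $d=sh$, and then $m'=m-s(h-1)<m$.

So the process terminates. Finally, delete from $B$ the components with $m=0$, which are not polar. A node that thereby becomes a smooth point has $h\le1$. ∎

On a good pair, call a smooth point of $B$ *special* if it lies on a tangent component and $b(p)=0$. Let $\Sigma$ be the finite set of special points. At a special point, $(a(p),b_y(p))\neq(0,0)$.

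Blow up a special point. In the chart $y=xy_1$, the new pair $(a,b)$ restricts on the exceptional curve to
$$\big(a(p),\ b_x(p)+(b_y(p)-a(p))y_1\big).$$
At the new node its value is $(a(p)-b_y(p),\,b_y(p))$. Hence the new pair is good, and the exceptional curve has the same order $m$ and contains at most one special point.

Each special point therefore starts a finite or infinite chain of infinitely near special points. After blowing up the finite chains, we may assume that all chains are infinite.

### 3.3. Proof of Proposition 3

Let $D$ be the reduced polar divisor, $\Delta=\sum m(C)C$, and $M=\max m(C)$. We claim that on any good pair
$$\tau\cdot D\le M\sum_{p\in\Sigma}e(p).\tag{8}$$

*Proximity.* Let $u$ be a local equation of $\Delta$. Near a point of $B$, one of $g=x$, $y$, $1+y$ makes $u\,\delta g/g$ a unit, unless the point is special with $a(p)=0$. At such a point, $(x,b)$ is the maximal ideal, and $g=1+y$ gives $(u,u\,\delta g/g)=(x^m,b)$. So in all cases $(u,u\,\delta g/g)\supset I_\Sigma^M$ locally. By (3), there are finitely many $g_j\in L^*$ such that
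$$\lambda_D\le M\lambda_\Sigma+\sum_j\log^+|g_j'/g_j|+O(\log|z|).\tag{9}$$

*Counting.* We show that $n_D(z)\le n_\Sigma(z)$. Use a fine cover and a chart dominant at $z$. The functions $x,y$, and hence $x',y'$, are holomorphic at $z$. Only charts around points $p\in D$ matter.

- Let $p$ be a nonspecial smooth point of $B$. Then either $x^m\delta y$ is a unit, or $m\ge2$ and $x^{m-1}\delta x$ is a unit. So $x(z)\ne0$.
- Let $p$ be a node, and say that $a=x^{m-1}y^n\delta x$ is a unit. Then $y(z)\ne0$. Suppose that $x(z)=0$ and $\{x=0\}$ is polar. Then $m=1$, so this component is tangent. On a small chart, a power of $y$ therefore lies in $(x,b)$. But $b=xy^{n-1}\delta y$ vanishes at $z$, a contradiction.
- Let $p$ be special, and suppose $x(z)=0$. Then $\operatorname{ord}_zb\ge\operatorname{ord}_zx$ by (6). Since $p$ is an isolated zero of $(x,b)$, we get $n_\Sigma(z)\ge1$. If $a(p)\ne0$, then $\operatorname{ord}_zx=1$. Otherwise $(x,b)=I_p$, and $n_\Sigma(z)=\operatorname{ord}_zx$.

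Together with (9) and (1), this proves (8).

Now blow up all special points, $n$ times in succession, obtaining $\pi_n:S_n\to S$. Every exceptional curve contains a special point when it appears, so it is polar. Every centre is a smooth point of the polar locus. Thus $D_n=\pi_n^*D$, while $M$ and the number of special points are unchanged. By (8),
$$\tau_S\cdot D\le M\sum_{p\in\Sigma_n}e(p).$$
By (5), $\sum_n\sum_{p\in\Sigma_n}e(p)^2\le\tau_S^2$. The right side above therefore tends to zero. Hence $\tau_S\cdot D=0$. ∎

## 4. Three lemmas on the polar locus

**Lemma 5.** *A negative definite connected component $B$ of the polar locus contains a $(-1)$-curve.*

*Proof.* Suppose not. Contract $B$ to a point of a normal algebraic space [A2]. Take a small affine étale neighbourhood $V$ of that point. Then $B$ is the exceptional curve of the minimal resolution of $V$. The derivation $\delta$ is regular off the point, hence on $V$ by normality.

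By Zariski's theorem, $V$ is resolved by repeatedly blowing up singular points and normalizing. By Seidenberg [Se], in characteristic zero a derivation preserves the maximal ideal of an isolated singular point and extends to the normalization. Linearity over $k$ is not needed. A derivation preserving an ideal also extends to its blow-up. So $\delta$ is regular on a resolution that dominates the minimal one. This contradicts the polarity of $B$. ∎

**Lemma 6.** *Let $B=\bigcup C_i$ be an snc connected component of the polar locus. Suppose $Y=\sum y_iC_i$ has positive integer coefficients and $Y\cdot C_i=0$ for all $i$. Then $K_S\cdot Y\le0$ or $\mathcal O(S\setminus B)\ne k$.*

*Proof.* Put $m_i=m(C_i)\geq1$ and $\Delta=\sum m_iC_i$. The local derivations $\partial$ in (2), for coordinates adapted to $B$, differ by logarithmic vector fields. So the fields $\delta-\partial$ glue to a section $\sigma$ of $T_S(-\log B)(\Delta)|_B$.

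On a tangent component, $\sigma$ has nonzero image in $T_{C_i}(-\log(B-C_i))(\Delta)$. Taking degrees,
$$\Delta\cdot C_i\ge(K_S+B)\cdot C_i.\tag{10}$$
If all components are tangent, summing with weights $y_i$ gives $K_S\cdot Y\le0$. So assume that some component is transverse. We construct a nonconstant function on $S\setminus B$.

*Step 1: the tangent components can be contracted.* The argument is in the spirit of the Camacho–Sad formula. Since $\mathcal O(Y)|_{C_i}$ has degree zero, its class in $H^1(C_i,\Omega^1)$ vanishes. So there is a section of $\Omega^1_S(\log B)|_{C_i}$ that differs from $du/u$ by a regular form on $C_i$, for each local equation $u$ of $Y$. Pairing it with $\sigma$ gives
$$\ell_i\in H^0(C_i,\mathcal O(\Delta)).$$
At a node of $C_i\cup C_j$, both $\ell_i$ and $\ell_j$ equal $y_ia+y_jb$, in the notation of (7). On a transverse component, $\ell_i\not\equiv0$.

Let $B^0$ be the union of the components with $\ell_i\equiv0$, and let $B^+$ be the union of the others. Split $Y=Y^0+Y^+$ accordingly. For $C_i\subset B^+$, the section $\ell_i$ vanishes on $C_i\cap B^0$, so
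$$\Delta\cdot C_i\ge B^0\cdot C_i.\tag{11}$$
Using (11) on $B^+$ and (10) on $B^0$, we get
$$0=\Delta\cdot Y\ \ge\ B^0\cdot Y^++(K_S+B)\cdot Y^0=(K_S+B^+)\cdot Y^0=:I.$$

Every proper subcurve of $B$ is negative definite, by Zariski's lemma. Contract $(-1)$-curves $E$ in $B^0$ successively, as long as possible. Each contraction decreases $I$ by
$$(B^+\cdot E-1)\,(Y^+\cdot E)\ge0.$$
Suppose that some of $B^0$ survives. Then $K\cdot Y^0\ge0$ by adjunction, and $B^+\cdot Y^0>0$ by connectedness. This gives $I>0$, which is false.

So $B^0$ is contracted entirely, $B^+\cdot E\le1$ at each step, and (11) is an equality. In particular, $B^+$ maps isomorphically to its image and is connected.

For a tangent $C_i\subset B^+$, (10) and equality in (11) give
$$2g(C_i)-2+(B^+-C_i)\cdot C_i\le0.$$
As $B^+$ is connected and contains a transverse component, its tangent components form disjoint chains of smooth rational curves. Contract these too. The resulting singularities are rational, so we obtain a normal projective $\mathbb Q$-factorial surface $\bar S$ [A1]. The images $\bar B,\bar Y,\bar\Delta$ have only transverse components, and $\bar\Delta\cdot\bar Y=0$.

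*Step 2: solving $\delta t=1$ formally.* Along a transverse $C_i$, every $g\in L^*$ satisfies
$$\delta g/g=(\operatorname{ord}_{C_i}g)\,a/x^{m_i}+\text{terms of lower pole order}.\tag{12}$$
Choose $n$ with $n\bar Y$ and $n\bar\Delta$ Cartier, and let $u$ be a local equation of $n\bar Y$. By (12), the functions $(\delta u/u)^n$ glue to a section of $\mathcal O(n\bar\Delta)|_{\bar B}$ that is nonzero on every component. Since $\bar\Delta\cdot\bar Y=0$, this section vanishes nowhere. So $w=u/\delta u$ is a local equation of $\bar\Delta$.

Put $\mathcal F_j=\mathcal O(-j\bar B)$. The local operator $g\mapsto\delta(wg)$ preserves each $\mathcal F_j$. By (12), it acts on the stalk of $\mathcal F_j/\mathcal F_{j+1}$ at the generic point of $C_i$ as multiplication by $(m_i+j)/(ny_i)>0$. This sheaf embeds in the sum of its generic stalks. So the operator on it satisfies a polynomial over $\mathbb Q$ with nonzero constant term, and is bijective.

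Consequently, for each $N$,
$$\delta:\ \mathcal O(-\bar\Delta)/\mathcal O(-\bar\Delta-N\bar B)\longrightarrow\mathcal O/\mathcal F_N$$
is an isomorphism of sheaves of groups. Let $t=\delta^{-1}(1)$. Locally $t=wg$, and $g$ is a unit because it restricts to $ny_i/m_i$ on $C_i$.

Take $J>h^1(\bar S,\mathcal O)$ and $N$ large. Then $t^{-1},\dots,t^{-J}$ are linearly independent sections of $\mathcal O(J\bar\Delta)/\mathcal O$. A nontrivial $k$-linear combination lifts to $H^0(\bar S,\mathcal O(J\bar\Delta))$. This is the required function. ∎

Given a rational 2-form $\omega$, define the $k$-linear vector field $X_H$ by $\iota_{X_H}\omega=dH$. Call a derivation *logarithmic* if it is regular and preserves the ideal of $B$. Derivations preserving $k$ act on forms over $k$ by the Lie derivative $\mathcal L_\delta(g\,dh)=\delta g\,dh+g\,d(\delta h)$.

**Lemma 7.** *Let $B$ be an snc curve containing the polar locus, with $\mathcal O(S\setminus B)=k$. Suppose $\operatorname{div}\omega=-W$, where $W$ is effective with support $B$. Then $B$ is covered by open sets $V_\alpha$, with functions $H_\alpha\in\mathcal O(V_\alpha\setminus B)$, such that $\delta-X_{H_\alpha}$ is logarithmic on $V_\alpha$ and $H_\alpha-H_\beta\in\mathcal O(W-B)$.*

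*Proof.* We have $\mathcal L_\delta\omega=\gamma\omega$ with $\gamma\in\mathcal O(S\setminus B)=k$. In coordinates adapted to $B$, also $\mathcal L_\partial\omega\in\mathcal O\cdot\omega$. So $\eta=\iota_{\delta-\partial}\,\omega$ satisfies $d\eta\in\Omega^2(\log B)(W-B)$.

Suppose $\eta\in\Omega^1(\log B)(F)$ with $F\ge W-B$. Suppose also that the coefficient $n$ of $C=\{x=0\}$ in $F$ exceeds its coefficient in $W-B$. Put $\xi=x\partial_x$. Modulo $\Omega^1(\log B)(F-C)$, Cartan's formula gives
$$-n\eta\equiv\mathcal L_\xi\eta\equiv d(\iota_\xi\eta).$$
So subtracting an exact form lowers the pole. By induction, there is $H_\alpha$ with $\eta-dH_\alpha\in\Omega^1(\log B)(W-B)$.

Contraction with $\omega$ identifies this last sheaf with $T_S(-\log B)$. This proves the first assertion. It also shows that $d(H_\alpha-H_\beta)\in\Omega^1(\log B)(W-B)$. The second assertion follows, since $\xi$ preserves any positive pole order along $C$. ∎

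## 5. The structure of the surface

**Proposition 8.** *One of the following holds.*

**(R)** *$\delta$ is regular on some model.*

**(F)** *There is a differential subfield $L_1$, of transcendence degree one over $k$ and algebraically closed in $L$, such that $\delta$ is regular on the curve of $L/L_1$.*

**(H)** *On some model the polar locus $B$ is connected and snc, and $U=S\setminus B$ has $\mathcal O(U)=k$. There is a 2-form with divisor $-W$, where $W$ is effective with support $B$ and is orthogonal to every component of $B$. Moreover, either $S$ is rational and $W$ is a nonreduced curve of Kodaira's list, or $U$ is a nontrivial $\mathbb G_a$-torsor over an elliptic curve.*

*Proof.* Start with the model constructed in §3. Suppose first that its polar locus is negative definite. Contract polar $(-1)$-curves as long as possible. By Lemma 5 nothing remains, and (R) holds.

Otherwise some connected component $B$ of the polar locus is not negative definite. By the Hodge index theorem, $\tau^2=0$, and the intersection form on $\tau^\perp$ is negative semidefinite with kernel $\mathbb R\tau$. So $B$ is the support of a primitive effective divisor $Y$ numerically proportional to $\tau$. All polar curves are orthogonal to $Y$. Put $U=S\setminus B$.

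Suppose $g\in\mathcal O(U)\setminus k$. Its divisor of poles is nef and supported on $B$, hence is a multiple of $Y$. As $Y^2=0$, the function $g$ defines a morphism $S\to\mathbb P^1$, and all polar curves lie in fibres. So $\delta g$ has no poles on the generic fibre. It therefore lies in the algebraic closure $L_1$ of $k(g)$ in $L$. This gives (F).

Assume from now on that $\mathcal O(U)=k$. Connected finite étale covers of $U$ then also have only constant functions, as one sees from characteristic polynomials. Lemma 6 gives $K_S\cdot Y\le0$.

Contract $(-1)$-curves orthogonal to $Y$ until none remain. This changes neither $K_S\cdot Y$ nor $\mathcal O(U)$. Suppose that a curve $C$ has $C\cdot Y=0$ and $K_S\cdot C<0$. It must be smooth rational with $C^2=0$. Then $B$ is a full fibre of a ruling, contrary to $\mathcal O(U)=k$. Hence
$$C\cdot Y=0\ \Longrightarrow\ K_S\cdot C\ge0.\tag{13}$$
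It follows that $K_S$ is orthogonal to every component of $Y$. So $Y$ has one of the configurations in Kodaira's list of elliptic fibres. We now go through the Enriques classification.

*Nonnegative Kodaira dimension.* The components of an effective pluricanonical divisor are orthogonal to $Y$. So $K_S$ is nef by (13), and it is not big. If the Kodaira dimension is one, $B$ is a full fibre of the elliptic fibration. If it is zero, pass to an étale cover that is a K3 or abelian surface. There the pull-back of $2Y$ moves. Both cases contradict $\mathcal O(U)=k$.

*$S$ is ruled over a curve $E$ of positive genus.* Since $K_S\cdot Y=0$, some component of $B$ is horizontal. By Kodaira's list, $Y=B$ is smooth elliptic. So $E$ is elliptic and $B\to E$ is étale.

The class $K_S+2B$ is nonnegative on fibres and on $(-1)$-curves, hence nef by the cone theorem. Thus $K_S^2\ge0$, and $S$ is a $\mathbb P^1$-bundle over $E$.

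Let $N=\mathcal O(B)|_B$. The bundle $T_S(-\log B)|_B$ is an extension of two trivial bundles. The nonzero section $\sigma$ from Lemma 6 therefore shows that $N$ is torsion.

If $B\to E$ had degree greater than one, base change to $B$ would split $B$ into disjoint sections. The complement of one of them would be the total space of a torsion line bundle, which has nonconstant functions. So $B$ is a section, and $U$ is a torsor under $N^{-1}$. For the same reason this torsor is nontrivial, which forces $N$ to be trivial. Then $K_S\sim-2B$.

Finally, $U$ contains no complete curve, since averaging a multisection would trivialize the torsor. So $B$ is the whole polar locus, and (H) holds.

*$S$ is rational.* By Riemann–Roch there is $G\in|K_S+Y|$. We have $G\cdot Y=0$, so $G^2=K_S\cdot G\ge0$ by (13). Thus $G$ is numerically, hence $\mathbb Q$-linearly, a multiple of $Y$. No multiple of $Y$ moves and $Y$ is primitive, so $G=jY$ for an integer $j\geq0$. Since $K_S$ is not effective, $j=0$. So some 2-form $\omega$ has divisor $-Y$.

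By Lemma 5, a second component of the polar locus could not be negative definite. It would then support a divisor linearly equivalent to a multiple of $Y$, which is impossible. So $B$ is the whole polar locus.

It remains to exclude the reduced types $I_n$, $II$, $III$, $IV$. For these, pass to the minimal snc resolution. There $\omega$ has a simple pole on every boundary component, except for a double pole on the last exceptional curve in types $II$, $III$, $IV$. So $W-B$ is zero or a $(-1)$-curve, and $H^1(\mathcal O(W-B))=0$.

The $H_\alpha$ of Lemma 7 therefore agree, modulo $\mathcal O(W-B)$, with an element of $\mathcal O(U)=k$. Then $\delta$ is regular, a contradiction. The nonreduced types have snc support, so (H) holds. ∎

## 6. Proof of Theorem A

Take $k=\mathcal P$, and let $L$ be the differential field generated by $f$ over $k$. It is finitely generated, of transcendence degree at most two. It suffices to prove that $T(r,f)\le\exp(r^c)$ for large $r$.

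Degree zero is trivial, and degree one is Lemma 2. In degree two we apply Proposition 8. In case (R), (3) and (4) show that $f$ has finite order.

### Case (F)

The elements of $L_1$ have finite order, and $f$ is algebraic over $L_1(w)$ for any $w\in L\setminus L_1$. So it suffices to find one such $w$ with
$$\iint_{R<|z|<r}(w^\#)^2\le\exp(r^c).\tag{14}$$
We apply Lemma 1 to $L/L_1$.

**Genus zero.** After a Möbius transformation over $L_1$, we have $L=L_1(w)$ with $w'+w^2=Q\in L_1$. Consider the form
$$\theta=\frac{w+\bar wQ}{1+|w|^2}\,dz=\Big(w+\frac{\partial}{\partial z}\log(1+|w|^2)\Big)dz .$$
It is smooth off the poles of $Q$. It satisfies $|\theta|\le(1+|Q|)|dz|$ and $d\theta=(w^\#)^2\,d\bar z\wedge dz$.

Let $z_j$ be a pole of $Q$, and let $l_j\ge0$ be the pole order of $w$ there. The integral of $\theta$ around a shrinking circle about $z_j$ tends to $2\pi i(\operatorname{Res}_{z_j}w-l_j)$. We claim that this is $O(|z_j|^c)$. Use subscripts for Laurent coefficients at $z_j$.

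- If $l_j=1$, then $w_{-1}^2-w_{-1}=Q_{-2}$.
- If $l_j\ge2$, then $\nu_j=2l_j$ and $w_{-l_j}^2=Q_{-\nu_j}$. The remaining polar coefficients of $w$ are obtained recursively by polynomial operations and division by $2w_{-l_j}$.

In both cases Lemma 2(b) gives the claim.

By Lemma 2(a) and (c), there are $O(r^c)$ poles, and each interval $[r,r+1]$ contains the radius of a circle on which $|Q|\le\exp(r^c)$. Stokes' theorem gives (14).

**Genus one.** Choose a finite Galois extension $L_2/L_1$, with group $\Gamma$, such that $L_2L=L_2(\xi)$. Here $\xi=(u,v)$ is a point of a constant Weierstrass curve $E$, and $u'/v\in L_2$. For $\sigma\in\Gamma$ we have $\sigma\xi=\epsilon_\sigma\xi+\xi_\sigma$, where $\xi_\sigma\in E(L_2)$ and $\epsilon:\Gamma\to\operatorname{Aut}(E,0)$ is a homomorphism. Put
$$\tilde\xi=(\tilde u,\tilde v)=\sum_\sigma\epsilon_\sigma^{-1}\sigma\xi .$$
This point is a translate of $|\Gamma|\xi$, and $\sigma\tilde\xi=\epsilon_\sigma\tilde\xi$. By additivity of the invariant differential, $\mu=\tilde u'/\tilde v$ lies in $L_2$. Since $\epsilon_\sigma^{12}=1$,
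$$w=\tilde u^6\in L\setminus L_1,\qquad Q=\mu^{12}\in L_1 .$$

Locally, $\tilde\xi$ is a finitely-valued holomorphic map to $E$ that pulls $du/v$ back to $\mu\,dz$. This has two consequences. First, $w^\#\le c|Q|^{1/12}$. Second, the Puiseux expansion of $\mu$ at any point has order greater than $-1$, so the large poles of $Q$ have order at most $11$.

By Lemma 2(c), $(w^\#)^2\le\exp(|z|^c)\,d(z)^{-11/6}$. This is locally integrable and there are $O(r^c)$ poles, so (14) follows.

### Case (H)

We glue the local Hamiltonians into a function whose logarithm varies slowly along the solution. This is a uniform version of the energy estimates used for individual Painlevé equations, for example in [DJ].

Write $W=\sum w_iC_i$, and take the $H_\alpha$ from Lemma 7. Let $n_i$ be the larger of $w_i-1$ and the pole order of $H_\alpha$ along $C_i$. It does not depend on $\alpha$. Put $Z=\sum n_iC_i$ and $\mu=\max n_i/w_i$. Since $\delta$ has poles, $\mu\ge1$.

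If $n_i=\mu w_i$, the $H_\alpha$ define a nonzero section of $\mathcal O(Z)|_{C_i}$. Hence
$$0\le Z\cdot C_i=(Z-\mu W)\cdot C_i\le0 .$$
So this section has no zeros, and $n_j=\mu w_j$ for every neighbour $C_j$. By connectedness, $Z=\mu W$. After shrinking the charts, $\operatorname{div}H_\alpha=-Z$ on $V_\alpha$.

Add charts contained in $U$, with $H_\alpha=1$ on them. Refine to a cover $V_\alpha=\{s_\alpha\ne0\}$ as in §2. Put
$$G=Z-W+B,\qquad g_{\alpha\beta}=H_\alpha/H_\beta,\qquad\psi_{\alpha\beta}=\frac{\delta(s_\alpha/s_\beta)}{s_\alpha/s_\beta}.$$
Lemma 7 gives three facts.

- The function $\delta H_\alpha/H_\alpha$ is regular on $V_\alpha$, because $X_{H_\alpha}H_\alpha=0$.
- We have $\delta\mathcal O\subset\mathcal O(G)\subset\mathcal O(Z)$.
- The function $g_{\alpha\beta}$ is a unit on $V_\alpha\cap V_\beta$, and $g_{\alpha\beta}^{\pm1}-1\in\mathcal O(-G)$.

In particular, $(g_{\alpha\beta}^{\pm1}-1)\psi_{\alpha\beta}$ is regular on $V_\alpha\cap V_\beta$.

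Define functions of $z$ by
$$\rho_\alpha=\frac{|s_\alpha|^{2N}}{\sum_\gamma|s_\gamma|^{2N}},\qquad\Lambda=\sum_\alpha\rho_\alpha\log|H_\alpha|^2 .$$
If $g\in\mathcal O(V_\alpha\cap V_\beta)$ and $N$ is large, then $g\,(s_\alpha s_\beta/s_\gamma^2)^N$ is regular on every $V_\gamma$. So (3) gives
$$\rho_\alpha\rho_\beta|g|\le|z|^c .\tag{15}$$
Likewise $\rho_\alpha|g|\le|z|^c$ for $g\in\mathcal O(V_\alpha)$. Fix $N$ large enough for the finitely many functions above.

Off a discrete set, $\partial\rho_\alpha/\partial z=N\sum_\beta\rho_\alpha\rho_\beta\psi_{\alpha\beta}$. Since $\psi_{\alpha\beta}=-\psi_{\beta\alpha}$,
$$\frac{\partial\Lambda}{\partial z}=\sum_\alpha\rho_\alpha\frac{\delta H_\alpha}{H_\alpha}+N\sum_{\alpha,\beta}\rho_\alpha\rho_\beta\,\psi_{\alpha\beta}\log|g_{\alpha\beta}| .$$
Now $\big|\log|g|\big|\le|g-1|+|g^{-1}-1|$. So (15) bounds the gradient of the real function $\Lambda$ by $|z|^c$. Integrating along paths that avoid the discrete set gives $|\Lambda|\le|z|^c$.

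If $\beta$ is dominant, then $\rho_\beta$ is bounded below. By (15),
$$\big|\Lambda-\log|H_\beta|^2\big|\le2\sum_\alpha\rho_\alpha\big|\log|g_{\alpha\beta}|\big|\le|z|^c .$$
Thus $|H_\beta|\le\exp(|z|^c)$. The function $\delta(s_\alpha/s_\beta)/H_\beta$ is regular on $V_\beta$, so $|(s_\alpha/s_\beta)'|\le\exp(|z|^c)$. Now (4) completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Take $k=\mathcal A$. The field $L$ has transcendence degree two, and $f\notin\mathcal P$. Apply Proposition 8. Case (R) is conclusion 1.

**Case (F).** Lemma 1 applies to $L/L_1$. An element of $L_1\setminus\mathcal A$ is a non-algebraic meromorphic function on a finite algebraic cover of $\mathbb C$. So it has an essential singularity at some place over infinity. Expanding at that place re-embeds $L$ in $\mathcal M$ in such a way that $L_1\not\subset\mathcal P$. Lemmas 2 and 1 now apply to $L_1/\mathcal A$. This is conclusion 2.

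**Case (H), with $S$ rational.** We use two published results. Their algebraic assertions hold over $\mathcal A$, which is abstractly isomorphic to $\mathbb C$.

- (Sakai [Sa], building on Okamoto [O].) Let $S$ be a rational surface with $|-K_S|=\{W\}$, where $W$ is nonreduced and orthogonal to its components. Then $(S,W)$ is the compactified space of initial conditions of a Painlevé equation, for some value $t$ of the time and some parameters $a_j$ (the root variables). These are normalized so that an integer combination of them equals $1$. The Painlevé system is regular on $U$. The periods of $\omega=dq\wedge dp$ on $U$ span $2\pi i\sum\mathbb Qa_j$ over $\mathbb Q$.
- (Saito–Takebe–Terajima [STT, §§1–2].) If moreover $U$ has only constant regular functions, then it has no nonzero regular algebraic vector field.

The first result gives $L=\mathcal A(q,p)$, with $t,a_j\in\mathcal A$. We show that the $a_j$ are constant. Spread $(S,W)$ out to a topologically trivial family over a small disc in the $z$-plane. We have $\mathcal L_\delta\omega=\gamma\omega$ with $\gamma\in\mathcal A$. Transporting compact 2-cycles by the local flow of $\delta$ shows that every period $\Pi$ satisfies $\Pi'=\gamma\Pi$.

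So the holomorphic functions $e^{-\int\gamma}$ and $a_je^{-\int\gamma}$ take values in a countable set. They are therefore constant, and $a_j\in\mathbb C$.

Multiplying the Painlevé system by $t'$ now defines a derivation $\delta_0$ of $L$ that extends $d/dz$ on $\mathcal A$ and is regular on $U$. By the second result, $\delta=\delta_0$. If $t$ were constant, $\delta$ would be regular on all of $S$. So $t$ is nonconstant, and conclusion 3 holds.

**Case (H), with $U$ a torsor.** Write the elliptic curve as $y^2=F(x)=x(x-1)(x-t)$. Its group $H^1(\mathcal O)$ is spanned by the polar part of $y/x$ at infinity. So there is a fibre coordinate $p$ over the affine part such that $\tilde p=p+y/x$ is a fibre coordinate near infinity.

The fields $\partial_p$ and $2y\partial_x-x\partial_p$ trivialize $T_U$. Since $\mathcal O(U)=\mathcal A$, they span all regular vector fields.

Let $\delta_0$ be the derivation in conclusion 4 with $\alpha=\beta=0$. Direct calculation gives
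$$\delta_0y=\tfrac\kappa2\big(F_xp+(3x+t-2)y\big),\qquad\delta_0\tilde p=\tfrac{\kappa t}2\Big(\tilde p-\frac px\Big),$$
$$\delta_0\Big(\frac xy\Big)=-\frac{\kappa x^2}{2y^2}\Big(x\tilde p+\frac{t(y-p)}x\Big).$$
So $\delta_0$ is regular on $U$. Therefore $\delta-\delta_0=\alpha(2y\partial_x-x\partial_p)+\beta\partial_p$ for some $\alpha,\beta\in\mathcal A$. This is conclusion 4. ∎
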